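\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\bS}{\mathbb S}
\newcommand{\bD}{\mathbb D}
\newcommand{\bA}{\mathbb A}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rmk}{Remark}[section]

\title{On global strong solutions with arbitrarily large initial data to two-dimensional Saint-Venant type and compressible Navier--Stokes equations subject to the BD entropy condition, without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

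\begin{document}
\maketitle

\begin{abstract}
The Bresch--Desjardins (BD) entropy has provided global weak solutions of the viscous shallow water equations for two decades. Regularity for large data has been obtained only recently, and only under rotational symmetry. We develop a two-dimensional regularity theory that needs neither symmetry, smallness nor capillarity. For a general class of BD viscosities with $\mu(\rho)\ge c\sqrt\rho$, and every $\gamma>1$, all periodic data of finite energy and BD entropy generate a global strong solution, which converges to equilibrium. In fact every weak solution in the entropy class is strong for positive times, with velocity in $L^\infty_tW^{2,p}_x$ for all $p<2$. The class contains laws that coincide with the Saint-Venant law $\mu=\rho$, $\lambda=0$ above any prescribed positive depth. Consequently, weak solutions of the unmodified viscous Saint-Venant system are strong as long as the depth stays bounded below. For classical solutions we exclude, at positive depth, all singularities of Type I and all singularities of algebraic rate. The main tool is a weighted Ladyzhenskaya inequality for the Lam\'e operator whose constant depends only on $\norm{\log\rho}_{H^1}$. We do not exclude drying for the unmodified system, and global classical regularity remains open.
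\end{abstract}

\tableofcontents

\section{Introduction}

On the torus $\Omega=\mathbb R^2/\mathbb Z^2$ we consider the barotropic Navier--Stokes system
\begin{equation}\label{NS}
\begin{cases}
\partial_t\rho+\div(\rho u)=0,\\
\partial_t(\rho u)+\div(\rho u\otimes u)+\nabla P(\rho)=\div\bS_\rho(u).
\end{cases}
\end{equation}
Here $P(\rho)=\rho^\gamma$ with $\gamma>1$, $\bD u=\frac12(\nabla u+\nabla u^T)$, and the stress obeys the BD relation:
\begin{equation}\label{BD}
\bS_\rho(u)=\mu(\rho)\bD u+\lambda(\rho)(\div u)I,\qquad \lambda(\rho)=\rho\mu'(\rho)-\mu(\rho).
\end{equation}
For $\mu=\rho$, $\lambda=0$ and $\gamma=2$ this is the viscous Saint-Venant system, and $\rho$ is the depth of the water. Finite-energy solutions of the incompressible Navier--Stokes equations in two dimensions are regular \cite{Lad}. Our aim is to find out how much of this survives for \eqref{NS}.

When the viscosities are constant, smooth solutions are global for data near equilibrium \cite{MN} or of small energy \cite{HLX}. Large data generate weak solutions, by Lions \cite{Lions} and Feireisl--Novotn\'y--Petzeltov\'a \cite{FNP}. In three dimensions smooth solutions can implode \cite{MRRS}.

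When the shear viscosity is constant and $\lambda=\rho^\beta$, Vaigant--Kazhikhov \cite{VK} found global strong solutions in two dimensions for large data and $\beta>3$. The range was enlarged to $\beta>4/3$ by Huang--Li \cite{HL}, to $\beta>1$ by Fan--Jiang--Li--L\"u \cite{FJLL}, and to $\beta=1$ in \cite{FHL,LLY}. Constancy of $\mu$ is essential in these works, because it makes the effective viscous flux and the vorticity solve Poisson equations.

Under \eqref{BD} the shear viscosity varies, but the entropy of Bresch--Desjardins--Lin \cite{BDL,BD} controls a derivative of the density. Global weak solutions were constructed by Li--Xin \cite{LX}, Vasseur--Yu \cite{VY}, Lacroix-Violet--Vasseur \cite{LV} and Bresch--Vasseur--Yu \cite{BVY}. Our starting point is the work of Huang--Meng--Zhang \cite{HMZ}. Extending Zhang \cite{Zhang}, they obtained large radial classical solutions for a range of laws $\mu=\rho^\alpha$ that includes the Saint-Venant system. Further radial results are due to Chen--Zhang--Zhu \cite{CZZ}, Huang--Meng \cite{HM} and K.~Li \cite{KLi}, and Huang--Lei--Meng \cite{HLM} allowed swirl. Without symmetry, large strong solutions have been obtained after adding a Korteweg capillarity term \cite{HMZK,GHMZ}, which makes the whole system parabolic.

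Symmetry enters through the effective velocity $v=u+\rho^{-1}\nabla\mu(\rho)$. It satisfies
\begin{equation}\label{eff}
\rho(\partial_tv+u\cdot\nabla v)+\nabla P=\div(\mu\bA u),\qquad \bA u=\tfrac12(\nabla u-\nabla u^T).
\end{equation}
For radial flows the right-hand side vanishes. One can then estimate $v$ in $L^p$ for some $p>2$, and the density is H\"older continuous. For general flows only $p=2$ is available. The viscosity is then not known to be continuous or even bounded, and all the known bounds are critical for the parabolic scaling.

In this article we show that these critical bounds suffice for strong regularity, however large they are, provided that $\mu(\rho)\ge c\sqrt\rho$ on the range of the density.

Section 2 states the results. Section 3 contains the elliptic estimates, and Section 4 proves that weak solutions are strong. Section 5 constructs global solutions and determines their large-time behavior. Section 6 treats classical solutions. A continuation lemma is proved in Section 7.

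\section{Main results}

Functions on $\Omega$ are identified with periodic functions on $\mathbb R^2$. We write $\norm{\cdot}_q$ for the norm of $L^q(\Omega)$, $\bar f=\int f=\int_\Omega f\,dx$, $(\nabla u)_{ij}=\partial_ju_i$ and $\dot f=\partial_tf+u\cdot\nabla f$. Put $a(s)=s\mu'(s)/\mu(s)$ and $\bD^0u=\bD u-\frac12(\div u)I$. Then
\begin{equation}\label{S}
\bS_\rho(u)=\mu\Big(\bD^0u+\big(a-\tfrac12\big)(\div u)I\Big),\qquad
\bS_\rho(u):\nabla u=\mu\Big(|\bD^0u|^2+\big(a-\tfrac12\big)(\div u)^2\Big).
\end{equation}

\begin{defi}[Admissible viscosity]
A function $\mu\in C^\infty(0,\infty)$ is admissible if, for some $M\ge1$ and all $s>0$,
\begin{equation}\label{A}
\tfrac12\le a(s)\le M,\qquad |sa'(s)|\le M,\qquad \mu(s)\ge M^{-1}\sqrt s .
\end{equation}
\end{defi}

The condition $a\ge\frac12$ is the physical restriction $\mu+2\lambda\ge0$. It makes $\mu(s)/\sqrt s$ nondecreasing, so the last condition in \eqref{A} restricts $\mu$ only near vacuum.

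\begin{rmk}\label{ex}
Let $\alpha>\frac12$. The law $\mu=\rho^\alpha+\eta\sqrt\rho$ is admissible for each $\eta>0$. Moreover, for each $h_*>0$ there is an admissible law with
\[
\mu(\rho)=\rho^\alpha,\qquad \lambda(\rho)=(\alpha-1)\rho^\alpha\qquad\text{for all }\rho\ge h_*.
\]
To obtain it, take a smooth nondecreasing $a$ equal to $\frac12$ on $(0,h_*/2]$ and to $\alpha$ on $[h_*,\infty)$, and set $\mu(s)=h_*^\alpha\exp\int_{h_*}^sa(\tau)\tau^{-1}d\tau$.
\end{rmk}

\subsection{Global strong solutions without symmetry}

\begin{defi}[Weak solution]\label{Dweak}
Let $0<T\le\infty$. A weak solution on $(0,T)$ is a pair $(\rho,u)$, with $\rho>0$ a.e.\ and $u\in L^1_{\rm loc}(0,T;W^{1,1})$, which solves \eqref{NS} in the sense of distributions and satisfies, for some $K<\infty$,
\begin{equation}\label{K}
\operatorname*{ess\,sup}_{0<t<T}\big(\norm{\log\rho}_{H^1}+\norm{\sqrt\rho\,u}_2\big)
+\Big(\int_0^T\!\!\int\mu(\rho)|\nabla u|^2\Big)^{1/2}\le K .
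\end{equation}
\end{defi}

For an admissible law, \eqref{K} is a consequence of the energy and BD estimates; see \eqref{ent}. By Trudinger's inequality it bounds $\rho^{\pm1}$ in $L^\infty(0,T;W^{1,p})$ for every $p<2$. The equations then make $\rho$ continuous in time with values in every $L^q$, $q<\infty$, and $\rho u$ weakly continuous with values in $L^{3/2}$. Initial data are attained in this sense.

\begin{defi}[Strong solution]
A weak solution is strong if, for all $0<\tau<T$, $1<p<2$ and $q<\infty$,
\begin{equation}\label{strong}
\begin{split}
\operatorname*{ess\,sup}_{\tau<t<T}\Big(&\norm{\rho^{\pm1}}_{W^{1,p}}+\norm{\rho_t}_p+\norm{u}_{W^{2,p}}+\norm u_{W^{1,q}}+\norm{u_t}_p\\
&+\norm{\sqrt\rho\,\dot u}_2+\int_t^{\min(t+1,T)}\norm{\dot u}_{W^{1,p}}^2\,ds\Big)<\infty .
\end{split}
\end{equation}
In particular, \eqref{NS} then holds almost everywhere.
\end{defi}

Let $\Gamma(s)=\int_1^s\mu'(\tau)\tau^{-1/2}d\tau$. We assume only that the data have finite energy and BD entropy:
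\begin{equation}\label{data}
\rho_0>0\ \text{a.e.},\qquad \Gamma(\rho_0)\in H^1(\Omega),\qquad \sqrt{\rho_0}\,u_0\in L^2(\Omega).
\end{equation}

\begin{thm}[Global strong solutions and large-time behavior]\label{T1}
Let $\mu$ be admissible and $\gamma>1$.
\begin{enumerate}
\item For all data satisfying \eqref{data}, system \eqref{NS} has a strong solution on $(0,\infty)$.
\item Every weak solution is strong. The bound in \eqref{strong} depends only on $\mu,\gamma,K,\tau,p,q$, and not on $T$.
\item Every weak solution on $(0,\infty)$ satisfies, for all $q<\infty$,
\[
\lim_{t\to\infty}\Big(\norm{\rho(t)-\bar\rho}_q+\norm{u(t)-\overline{\rho u}/\bar\rho}_{W^{1,q}}\Big)=0 .
\]
\end{enumerate}
\end{thm}

\begin{rmk}
In contrast with \cite{HMZ,CZZ,HM,HLM}, the data have no symmetry. In contrast with \cite{VK,HL,FJLL,FHL,LLY}, the shear viscosity varies over an unbounded range. No drag, capillarity or singular pressure is added. On the other hand, our solutions are less regular than those of the cited papers. We do not claim uniqueness or pointwise bounds on $\rho$; the data \eqref{data} need not satisfy such bounds.
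\end{rmk}

Let us describe the proof. Testing the momentum equation with $\dot u$, as in Hoff \cite{Hoff}, produces the term $\int\mu|\nabla u|^3$. At critical scaling this term can be absorbed if one has a Ladyzhenskaya inequality without any loss, namely
\begin{equation}\label{key}
\int\mu|\nabla u|^4\le C\,Y\Big(Y+\int\rho|\dot u|^2\Big),\qquad Y=1+\int\mu|\nabla u|^2 .
\end{equation}
Inequalities of this kind are usually proved by perturbation, which requires a nearly constant viscosity, as in Desjardins \cite{Des}, or a modulus of continuity. We have neither, since $|\nabla\log\rho|^2$ may concentrate.

Instead we freeze the coefficients on every dyadic ball around a point. Each scale then costs a factor $1+C\omega_j$, where $\omega_j$ is the mean oscillation of $\log\rho$ at that scale. In two dimensions the BD entropy bounds $\sum\omega_j^2$. It follows that the product of these factors lies in every $L^q$, with a bound that depends only on the entropy. To deduce \eqref{key}, we divide $\Omega$ into squares that all have the same viscous diffusion time. The densities cancel up to a factor $\rho/\mu^2$, which \eqref{A} bounds. Finally, to reach an arbitrary weak solution, we apply the estimates to linear problems with mollified coefficients and identify their limit by duality.

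\subsection{The viscous Saint-Venant system}

\begin{thm}[Weak solutions are strong away from drying]\label{T2}
Let $\mu=\rho^\alpha$ and $\lambda=(\alpha-1)\rho^\alpha$, with $\alpha>\frac12$ and $\gamma>1$. Let $(\rho,u)$ be a distributional solution of \eqref{NS} on $\Omega\times(0,T)$ with
\begin{equation}\label{class}
\rho^{\alpha-\frac12}\in L^\infty(0,T;H^1),\quad \sqrt\rho\,u\in L^\infty(0,T;L^2),\quad \rho^{\frac\alpha2}\nabla u\in L^2(0,T;L^2).
\end{equation}
If $\operatorname{ess\,inf}\rho>0$, then $(\rho,u)$ is a strong solution on $(0,T)$.
\end{thm}

\begin{rmk}
The case $\alpha=1$, $\gamma=2$ is the unmodified Saint-Venant system. The bounds \eqref{class} are those expressed by the energy and BD inequalities; see for instance \cite{LV}. No upper bound or continuity of the depth is assumed.
\end{rmk}

\subsection{Classical solutions}

For $(\rho_0,u_0)\in H^3$ with $\min\rho_0>0$, the local theory \cite{VH} gives a unique solution on a maximal interval $[0,T^*)$ with
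\[
(\log\rho,u)\in C([0,T^*);H^3),\qquad u\in L^2_{\rm loc}([0,T^*);H^4).
\]
If $T^*<\infty$, then $\norm{(\log\rho,u)}_{H^3}$ is unbounded. We call this the classical solution.

\begin{thm}[Absence of algebraic singularities]\label{T3}
Let $\gamma>1$ and let $(\rho,u)$ be a classical solution. Assume either that $\mu$ is admissible, or that $\mu=\rho^\alpha$ with $\alpha>\frac12$ and $\inf_{\Omega\times[0,T^*)}\rho>0$.
\begin{enumerate}
\item If $T^*<\infty$, there is $c>0$ such that, for all $t$ close to $T^*$,
\begin{equation}\label{rate}
\norm{\nabla\log\rho(t)}_4\ge\exp\Big(c\log^2\frac1{T^*-t}\Big),\qquad
\int_0^t\norm{\nabla u}_\infty ds\ge c\log^2\frac1{T^*-t}.
\end{equation}
In particular, neither $\norm{\nabla u}_\infty\le C(T^*-t)^{-1}$ nor $\norm{\nabla\log\rho}_4\le C(T^*-t)^{-N}$ can hold, whatever $C$ and $N$ are.
\item There is $\eps_0>0$, depending only on $\mu$, the mass and the energy and BD entropy of the data (and on $\inf\rho$ in the second case), with the following property. If for some $r_0\in(0,1)$
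\begin{equation}\label{mod}
|\log\rho(x,t)-\log\rho(y,t)|\le\frac{\eps_0}{\log(1/|x-y|)}\qquad(0<|x-y|\le r_0,\ 0\le t<T^*),
\end{equation}
then $T^*=\infty$.
\end{enumerate}
\end{thm}

\begin{rmk}
Theorem \ref{T3} falls short of global classical regularity. For $k=\log(e+\norm{\nabla\log\rho}_4)$ we obtain $k'\le g(t)e^{C\sqrt k}$ with $g\in L^2$, and this does not prevent blow-up. A smooth Saint-Venant flow can therefore break down only by drying, or at the super-algebraic rate \eqref{rate} while all the norms in \eqref{strong} stay bounded.
\end{rmk}

\section{Elliptic estimates at the level of the BD entropy}

In this section $\mu$ is admissible and $\varrho=e^\sigma$ is a periodic function with
\begin{equation}\label{sig}
\norm\sigma_{H^1(\Omega)}\le K .
\end{equation}
We abbreviate $\mu=\mu(\varrho)$, $a=a(\varrho)$ and $P=P(\varrho)$. Constants depend only on the law $\mu$, on $\gamma$, on $K$ and on the Lebesgue exponents involved. For a ball $B\subset\mathbb R^2$, let $(f)_B$ be the mean of $f$ on $B$, and put
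\[
\norm f_{q,B}=\big((|f|^q)_B\big)^{1/q},\qquad \varrho_B=e^{(\sigma)_B},\qquad \mu_B=\mu(\varrho_B).
\]

\subsection{Some useful estimates}

For $B=B(x,r)$ define
\[
\beta(x,r)=r\norm{\nabla\sigma}_{12/7,B},\qquad
\omega(x,r)=\norm{\sigma-(\sigma)_B}_{12,B},\qquad
\Theta(x,r)=\sum_{j\ge0}\omega(x,2^{-j}r).
\]
The Sobolev--Poincar\'e inequality gives $\omega\le C\beta\le C$ for $r\le4$.

\begin{lema}\label{Lw}
Let $q<\infty$ and let $B$ be a ball of radius $r\le4$. Then
\begin{gather}
\norm{e^{|\sigma-(\sigma)_B|}}_{q,B}+\norm{(\varrho/\varrho_B)^{\pm1}}_{q,B}+\norm{(\mu/\mu_B)^{\pm1}}_{q,B}+\norm{\varrho^{\pm1}}_q+\norm{\mu^{\pm1}}_q\le C,\label{w1}\\
\sum_{j=0}^n\beta(x,2^{-j}r)\le C\sqrt{n+1}\qquad(x\in\mathbb R^2,\ n\ge0),\label{w2}\\
\norm{e^{\Theta(\cdot,r)}}_{q,B}\le C.\label{w3}
\end{gather}
If $\nabla\sigma\in L^4$, then also
\begin{equation}\label{w4}
\norm\sigma_\infty+\sup_x\sum_{j\ge0}\beta(x,2^{-j})\le C\sqrt{\log(e+\norm{\nabla\sigma}_4)}.
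\end{equation}
\end{lema}

\begin{proof}
Trudinger's inequality \cite{Tru} states that the mean of $\exp\big(c|\sigma-(\sigma)_B|^2/\norm{\nabla\sigma}_{L^2(B)}^2\big)$ over $B$ is at most $C$, with absolute constants $c,C>0$. By \eqref{A}, $\log\mu$ is an $M$-Lipschitz function of $\sigma$. This gives \eqref{w1}.

Let $e_i$ be the $L^2$ norm of $\nabla\sigma$ on the annulus $B(x,2^{-i}r)\setminus B(x,2^{-i-1}r)$. H\"older's inequality on each annulus gives
\[
\beta(x,2^{-j}r)\le C\sum_{i\ge j}2^{-(i-j)/6}e_i .
\]
Hence $\sum_j\beta(x,2^{-j}r)^2\le C\sum_ie_i^2\le C$, and \eqref{w2} follows by Cauchy--Schwarz.

Let $m^{12/7}$ be the Hardy--Littlewood maximal function of $|\nabla\sigma|^{12/7}1_{2B}$. Since $12/7<2$, we have $\norm m_{L^2(\mathbb R^2)}\le C$. For $x\in B$ we have $\beta(x,2^{-j}r)\le2^{-j}rm(x)$. We use this bound for $j>\log_2(e+rm(x))$ and \eqref{w2} for the other indices. We get
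\[
\Theta(x,r)\le C\sqrt{\log(e+rm(x))},\qquad\text{so that}\qquad e^{q\Theta(x,r)}\le C\big(1+r^2m(x)^2\big).
\]
Averaging over $B$ proves \eqref{w3}.

The same splitting, with $\beta(x,2^{-j})\le C2^{-j/2}\norm{\nabla\sigma}_4$, bounds the sum in \eqref{w4}. Finally $|\sigma(x)-(\sigma)_{B(x,1)}|\le C\Theta(x,1)$, by telescoping the means.
\end{proof}

We shall use \eqref{w1} constantly to insert or remove powers of $\varrho$ and $\mu$, at the price of an arbitrarily small change of Lebesgue exponent. In the rest of this section $\sigma$ is of class $C^1$, but no constant depends on this.

\begin{lema}[Weighted Korn inequality]\label{Lk}
If $w\in C^1(\mathbb R^2;\mathbb R^2)$ has compact support, then
\[
\int_{\mathbb R^2}\mu|\nabla w|^2\le C\int_{\mathbb R^2}\mu|\bD^0w|^2.
\]
The same inequality holds on $\Omega$ for periodic $w$.
\end{lema}

\begin{proof}
By \eqref{w1} and periodicity, $\sup_B(\mu)_B(\mu^{-1})_B\le C$, that is, $\mu$ is an $A_2$ weight. Calder\'on--Zygmund operators are bounded on $L^2(\mu\,dx)$ with a norm controlled by this supremum \cite{CF}. For $W=w_1+iw_2$ we have
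\[
|\bD^0w|^2=2|\bar\partial W|^2,\qquad |\nabla w|^2=2|\partial W|^2+2|\bar\partial W|^2,
\]
and $\partial W$ is the Beurling transform of $\bar\partial W$. This proves the first claim. For periodic $w$, apply it to $\chi(x/R)w$ with a cut-off function $\chi$, divide by $R^2$, and let $R\to\infty$.
\end{proof}

\subsection{A pointwise bound for the gradient}

The next proof is a Campanato iteration, of the kind used for coefficients of Dini mean oscillation by Dong--Kim \cite{DK} and for potential estimates by Kuusi--Mingione \cite{KM}. The closest result is that of Lan \cite{Lan}, who obtains uniform $L^p$ gradient bounds for systems with critical Sobolev coefficients of bounded symmetric part, also through a pointwise potential estimate. Degenerate weights whose logarithm is small in BMO are treated in \cite{BDGP}. We need to allow degeneracy and large size at once.

\begin{prop}\label{Ppt}
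Let $w\in C^1(\Omega)$ solve $\div\bS_\varrho(w)=\mu f$ with $f\in L^2$, and put $F(x,r)=r\norm f_{3/2,B(x,r)}$. For all $x$ and all $r\le2$,
\begin{equation}\label{pt}
|\nabla w(x)|\le Ce^{C\Theta(x,r)}\Big(\norm{\nabla w}_{3/2,B(x,r)}+\sum_{j\ge0}F(x,2^{-j}r)\Big).
\end{equation}
\end{prop}

\begin{proof}
Write $B=B(x,r)$, $B'=B(x,r/2)$, $F=F(x,r)$ and $\omega=\omega(x,r)$.

\emph{Step 1: a Caccioppoli inequality.} Let $\chi\in C_c^\infty(B)$ satisfy $0\le\chi\le1$, $\chi=1$ on $B'$ and $|\nabla\chi|\le C/r$. Put $\tilde w=w-(w)_B$. We test the equation with $\chi^2\tilde w$, use \eqref{S}, and apply Lemma \ref{Lk} to $\chi\tilde w$. Young's inequality then gives
\[
\int_B\mu\chi^2|\nabla w|^2\le Cr^{-2}\int_B\mu|\tilde w|^2+C\int_B\mu|f||\tilde w| .
\]
Since $\norm{\tilde w}_{6,B}\le Cr\norm{\nabla w}_{3/2,B}$ and $\norm{\mu/\mu_B}_{6,B}\le C$, we obtain
\begin{equation}\label{cac}
\norm{\sqrt{\mu/\mu_B}\,\nabla w}_{2,B'}\le C\big(\norm{\nabla w}_{3/2,B}+F\big).
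\end{equation}

\emph{Step 2: freezing the coefficients.} Let $L=\frac12\Delta+(a(\varrho_B)-\frac12)\nabla\div$. These operators have constant coefficients and are uniformly elliptic, by \eqref{A}. We have
\[
Lw=\div H+\frac{\mu}{\mu_B}f,\qquad H=\mu_B^{-1}\big(\bS_{\varrho_B}(w)-\bS_\varrho(w)\big).
\]
Both $\log\mu$ and $a$ are $M$-Lipschitz in $\sigma$, so
\[
|H|\le C|\sigma-(\sigma)_B|\,e^{2M|\sigma-(\sigma)_B|}\sqrt{\mu/\mu_B}\,|\nabla w| .
\]
H\"older's inequality with exponents $12,12,2$, together with \eqref{w1}, \eqref{cac} and $\omega\le C$, yields
\[
\norm H_{3/2,B'}\le C\omega\norm{\nabla w}_{3/2,B}+CF,\qquad r\norm{\mu f/\mu_B}_{1,B'}\le CF .
\]
Let $\zeta$ be the convolution of the fundamental solution of $L$ with $\div(H1_{B'})+1_{B'}\mu f/\mu_B$. The gradient of the fundamental solution is $O(|x|^{-1})$, which is locally in $L^{3/2}$. Combining this with the Calder\'on--Zygmund inequality, we find
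\begin{equation}\label{z}
\norm{\nabla\zeta}_{3/2,B'}\le C\omega\norm{\nabla w}_{3/2,B}+CF .
\end{equation}
Set $\Phi(r)=\norm{\nabla w-(\nabla w)_B}_{3/2,B}$. Since $L(w-\zeta)=0$ in $B'$, interior estimates give
\[
r\sup_{B(x,r/4)}|\nabla^2(w-\zeta)|\le C\Phi(r)+C\norm{\nabla\zeta}_{3/2,B'} .
\]
Therefore, for $0<\delta\le\frac14$,
\begin{equation}\label{dec}
\Phi(\delta r)\le C_1\delta\,\Phi(r)+C\delta^{-4/3}\norm{\nabla\zeta}_{3/2,B'} .
\end{equation}

\emph{Step 3: iteration.} Fix $\delta=2^{-j_0}\le\frac14$ with $C_1\delta\le\frac12$. Let $\Phi_j,\omega_j,F_j$ be the quantities above at radius $\delta^jr$, and let $m_j=|(\nabla w)_{B(x,\delta^jr)}|$. By \eqref{z} and \eqref{dec},
\[
\Phi_{j+1}\le\tfrac12\Phi_j+C\omega_j(m_j+\Phi_j)+CF_j,\qquad m_{j+1}\le m_j+\delta^{-2}\Phi_j .
\]
Hence $V_j=m_j+2\delta^{-2}\Phi_j$ satisfies $V_{j+1}\le(1+C\omega_j)V_j+CF_j$. No smallness of $\omega_j$ is needed here. It follows that
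\[
V_j\le e^{C\sum_i\omega_i}\Big(V_0+C\sum_iF_i\Big).
\]
Since $m_j\to|\nabla w(x)|$, this proves \eqref{pt}.
\end{proof}

With $\nabla^\perp=(-\partial_2,\partial_1)$, formula \eqref{S} gives the identity
\begin{equation}\label{hel}
\mu^{-1}\div\bS_\varrho(w)=\nabla(a\div w)+\tfrac12\nabla^\perp\curl w+\mathcal E,\qquad |\mathcal E|\le C|\nabla\sigma||\nabla w|,
\end{equation}
where $\mathcal E=a\mu^{-1}\bS_\varrho(w)\nabla\sigma$.

\begin{prop}\label{Pq}
Let $\varrho$ and $w$ be smooth, and let $\div\bS_\varrho(w)=\mu f$. For $1<p<2\le q<\infty$ there is $s\in[\frac32,2)$ such that, for each ball $B$ of radius $r\le2$,
\begin{gather}
\norm{\nabla w}_{q,B}\le C\norm{\nabla w}_{3/2,2B}+Cr\norm f_{s,2B},\label{loc}\\
\norm{\nabla w}_q+\norm{\nabla^2w}_p\le C\norm f_s .\label{glob}
\end{gather}
\end{prop}

\begin{proof}
Choose $s$ with $\kappa:=1+\frac1q-\frac2s>0$. Young's convolution inequality, applied to $|f|^{3/2}1_{2B}$, gives
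\[
\norm{F(\cdot,2^{-j}r)}_{2q,B}\le C2^{-\kappa j}r\norm f_{s,2B}.
\]
Now \eqref{loc} follows from \eqref{pt}, \eqref{w3} and H\"older's inequality.

Testing the equation with $w-\bar w$ and using Lemma \ref{Lk}, we get
\[
\norm{\nabla w}_{3/2}^2\le C\int\mu|\nabla w|^2\le C\norm\mu_6\norm f_{3/2}\norm{w-\bar w}_6\le C\norm f_{3/2}\norm{\nabla w}_{3/2}.
\]
Together with \eqref{loc} for $r=1$, this bounds $\norm{\nabla w}_q$. By \eqref{hel} and the $L^p$ boundedness of the Helmholtz projections,
\[
\norm{\nabla^2w}_p\le C\norm f_p+C\norm{\nabla\sigma}_2\norm{\nabla w}_{2p/(2-p)} .
\]
After increasing $s$ if necessary, we obtain \eqref{glob}.
\end{proof}

\subsection{A weighted Ladyzhenskaya inequality}

\begin{prop}\label{PL}
Let $\varrho,w,\phi$ be smooth and periodic, let $\vartheta\in\{0,1\}$, and suppose that
\[
\div\bS_\varrho(w)=\varrho\phi+\vartheta\nabla P .
\]
Put $Y=1+\int\mu|\nabla w|^2$ and $Z=\int\varrho|\phi|^2$. Then, for $1<p<2$ and $q<\infty$,
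\begin{gather}
\norm{\nabla w}_q^2+\norm{\nabla^2w}_p^2\le C(1+Z),\label{L1}\\
\int\mu|\nabla w|^4\le CY(Y+Z).\label{L2}
\end{gather}
\end{prop}

\begin{proof}
The function $f=(\varrho\phi+\vartheta\gamma P\nabla\sigma)/\mu$ satisfies $\norm f_s\le C(1+Z)^{1/2}$ for each $s<2$, by \eqref{w1}. Thus \eqref{glob} gives \eqref{L1}.

By Lemma \ref{Lk} and the Lax--Milgram theorem, the equation $\div\bS_\varrho(w')=\nabla P$ has a periodic solution, which is smooth. By \eqref{L1} with $\phi=0$, it satisfies $\int\mu(|\nabla w'|^2+|\nabla w'|^4)\le C$. Subtracting $\vartheta w'$ from $w$, we may assume $\vartheta=0$ in the proof of \eqref{L2}.

\emph{Step 1: one square.} For a dyadic square $Q\subset Q_0=[0,1)^2$ of side $\ell$, let $B=B_Q$ be the concentric ball of radius $\ell$. Define
\[
t_Q=\ell^2\varrho_B/\mu_B,\qquad Y_Q=\int_{2B}\mu|\nabla w|^2,\qquad Z_Q=\int_{2B}\varrho|\phi|^2 .
\]
The number $t_Q$ is the viscous diffusion time of $Q$. Since $|(\sigma)_B-(\sigma)_{2B}|\le C$, H\"older's inequality and \eqref{w1} give, for $s<2$,
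\[
\norm{\nabla w}_{3/2,2B}^2\le\frac{CY_Q}{\ell^2\mu_B},\qquad
\ell^2\norm{\frac{\varrho\phi}\mu}_{s,2B}^2\le\frac{C\varrho_BZ_Q}{\mu_B^2},\qquad
\int_Q\mu|\nabla w|^4\le C\ell^2\mu_B\norm{\nabla w}_{8,B}^4 .
\]
We insert these bounds in \eqref{loc} with $q=8$, and use $\varrho_B\le M^2\mu_B^2$. The result is
\begin{equation}\label{oneQ}
\int_Q\mu|\nabla w|^4\le C\frac{\varrho_B}{\mu_B^2}\Big(\frac{Y_Q^2}{t_Q}+t_QZ_Q^2\Big)\le C\Big(\frac{Y_Q^2}{t_Q}+t_QZ_Q^2\Big).
\end{equation}

\emph{Step 2: comparing two squares.} Let $Q$ and $Q'$ have sides $\ell$ and $\ell'=2^{-n}\ell$, with $n\ge0$. Suppose that $2B_Q$ and $2B_{Q'}$ contain a common point $x$, modulo $\mathbb Z^2$. The means of $\sigma$ on $B_Q$ and on $B(x,3\ell)$ differ by at most $C$, and the same holds for $Q'$. Telescoping and \eqref{w2} therefore give $|(\sigma)_{B_Q}-(\sigma)_{B_{Q'}}|\le C\sqrt{n+1}$. Consequently
\begin{equation}\label{cmp}
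\big|\log(4^nt_{Q'}/t_Q)\big|\le C\sqrt{n+1}.
\end{equation}

\emph{Step 3: the partition.} By \eqref{sig}, $C^{-1}\le t_{Q_0}\le C$. Put $t_*=t_{Q_0}Y/(Y+Z)$, and let $\mathcal Q$ be the family of maximal dyadic squares with $t_Q\le t_*$. It is a finite partition of $Q_0$, because $\sigma$ is bounded. Applying \eqref{cmp} to a square and its parent, we see that
\[
C^{-1}t_*\le t_Q\le t_*\qquad(Q\in\mathcal Q).
\]
If $Q_0\in\mathcal Q$, this holds because then $t_*=t_{Q_0}$.

For two squares of $\mathcal Q$ whose doubled balls meet, \eqref{cmp} now reads $n\log4\le C\sqrt{n+1}$. Hence $n\le C$, and the balls $2B_Q$, $Q\in\mathcal Q$, have bounded overlap on the torus. Thus $\sum Y_Q\le CY$ and $\sum Z_Q\le CZ$. Summing \eqref{oneQ}, we conclude that
\[
\int\mu|\nabla w|^4\le C\big(Y^2/t_*+t_*Z^2\big)\le CY(Y+Z).\qedhere
\]
\end{proof}

\section{Regularity of weak solutions}

\subsection{Estimates for a linear system}

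Let $I=[t_0,t_1]$ with $t_1-t_0\le2$. Let $\log\varrho$ and $b$ be bounded on $\Omega\times I$, together with all their spatial derivatives. Assume that
\begin{equation}\label{coef}
\varrho_t+\div(\varrho b)=0,\qquad \sup_I\norm{\log\varrho}_{H^1}\le K,\qquad \int_I\!\int\mu(\varrho)|\nabla b|^2\le K^2 .
\end{equation}
In this subsection $\dot w=w_t+b\cdot\nabla w$. For $\vartheta\in\{0,1\}$ and smooth $g$, consider
\begin{equation}\label{lin}
\varrho\dot w=\div\mathbb T+\varrho g,\qquad \mathbb T=\bS_\varrho(w)-\vartheta P(\varrho)I .
\end{equation}
This linear system is strongly parabolic. For smooth $w(t_0)$ it has a unique solution, and all spatial derivatives of the solution are Lipschitz in $t$. By the equation, the same is true of $\dot w$. Put
\[
Y=1+\int\mu|\nabla w|^2,\quad Z=\int\varrho|\dot w|^2,\quad G=\int\varrho|g|^2,\quad
\Lambda=\norm{w(t_0)}_6^2+Y(t_0)+\int_IG\,dt .
\]

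\begin{prop}\label{PH}
For every $q<\infty$,
\begin{equation}\label{H1}
\sup_I\big(\norm w_6^2+Y\big)+\int_I\big(Z+\norm{\nabla w}_q^2\big)dt\le C\Lambda .
\end{equation}
If $g=0$, then also
\begin{equation}\label{H2}
\sup_I\,(t-t_0)Z+\int_I(t-t_0)\int\mu|\nabla\dot w|^2\,dt\le C\Lambda\exp\Big(C\int_I\norm{\nabla b}_4^2dt\Big).
\end{equation}
\end{prop}

\begin{proof}
We use the two multipliers of Hoff \cite{Hoff}. Note that $\nabla\dot w=(\nabla w)^{\cdot}+\nabla w\nabla b$ and $\dot\varrho=-\varrho\div b$. By \eqref{A}, we also have $|\lambda|+|\varrho\mu'|+|\varrho\lambda'|\le C\mu$.

Set
\[
\mathcal Y=C_0+\int\Big(\tfrac12\bS_\varrho(w):\nabla w-\vartheta P\div w\Big).
\]
Since $\int P^2/\mu\le C$, Lemma \ref{Lk} shows that $C^{-1}Y\le\mathcal Y\le CY$ when $C_0$ is large. Testing \eqref{lin} with $\dot w$ gives
\[
\mathcal Y'+Z\le C\int\big(\mu|\nabla w|^2+P^2/\mu\big)|\nabla b|+\sqrt{ZG}.
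\]
Let $D=\int\mu|\nabla b|^2$. We use Cauchy--Schwarz, the bound $\int P^4/\mu^3\le C$, and \eqref{L2} with $\phi=\dot w-g$. The integral on the right is then at most $C\sqrt{DY(Y+Z+G)}$. Hence
\[
\mathcal Y'+\tfrac12Z\le C(1+D)\mathcal Y+CG .
\]
By \eqref{coef} and Gronwall's inequality, $\sup Y+\int_IZ\le C\Lambda$. The bound for $\nabla w$ in $L^2(I;L^q)$ follows from \eqref{L1}. Finally,
\begin{equation}\label{mean}
\norm w_6\le C\Big|\int\varrho w\Big|+C\norm{\nabla w}_{3/2}
\end{equation}
and $\frac d{dt}\int\varrho w=\int\varrho g$. This proves \eqref{H1}.

Now let $g=0$. Applying $\partial_t+\div(b\,\cdot)$ to each component of \eqref{lin}, we obtain
\[
\varrho\,\ddot w_i=\partial_j\big(\dot{\mathbb T}_{ij}+\mathbb T_{ij}\div b-\mathbb T_{ik}\partial_kb_j\big).
\]
The matrix in parentheses equals $\bS_\varrho(\dot w)+R$, where $|R|\le C(\mu|\nabla w|+P)|\nabla b|$. We test with $\dot w$ and use Lemma \ref{Lk}, \eqref{w1} and \eqref{L1}:
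\[
Z'+c\int\mu|\nabla\dot w|^2\le C\int\frac{|R|^2}\mu\le C\norm{\nabla b}_4^2\big(1+\norm{\nabla w}_8^2\big)\le C\norm{\nabla b}_4^2(1+Z).
\]
Gronwall's inequality for $(t-t_0)(1+Z)$, together with \eqref{H1}, gives \eqref{H2}.
\end{proof}

\subsection{Mollification of a weak solution}

Let $(\rho,u)$ be a weak solution, and let $\eta_\eps\ge0$ be a standard mollifier in $x$, supported in $B(0,\eps)$ with $\eps\le1$. We use the density-weighted (Favre) average
\[
\rho_\eps=\eta_\eps*\rho,\qquad b_\eps=\rho_\eps^{-1}\,\eta_\eps*(\rho u).
\]
This pair is smooth in $x$ and solves the continuity equation exactly.

\begin{lema}\label{LF}
For almost every $t$ and every $q\in[\frac32,\infty)$,
\begin{equation}\label{F}
\norm{\log\rho_\eps}_{H^1}\le C,\qquad \int\mu(\rho_\eps)|\nabla b_\eps|^2\le C\int\mu(\rho)|\nabla u|^2,\qquad \norm{\nabla b_\eps}_q\le C\norm{\nabla u}_q .
\end{equation}
On bounded time intervals, $b_\eps\to u$ in $L^2_tL^q_x$, and $\rho_\eps$, $\mu(\rho_\eps)$, $\lambda(\rho_\eps)$, $P(\rho_\eps)$ converge in $L^\infty_tL^q_x$ to the corresponding functions of $\rho$.
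\end{lema}

\begin{proof}
Let $\sigma=\log\rho$ and $B=B(x,\eps)$. By \eqref{w1} and Jensen's inequality,
\[
C^{-1}\rho_B\le e^{\eta_\eps*\sigma(x)}\le\rho_\eps(x)\le C\rho_B .
\]
Hence $|\log\rho_\eps(x)|\le|(\sigma)_B|+C$ and $|\nabla\log\rho_\eps(x)|\le C\norm{\nabla\sigma}_{2,B}$. By Poincar\'e's inequality we also get $|b_\eps(x)-(u)_B|\le C\eps\norm{\nabla u}_{3/2,B}$. From the formula
\[
\nabla b_\eps(x)=\frac1{\rho_\eps(x)}\int_B\rho(y)\big(u(y)-b_\eps(x)\big)\otimes\nabla\eta_\eps(x-y)\,dy
\]
we then deduce
\[
|\nabla b_\eps(x)|\le C\norm{\nabla u}_{3/2,B}\le C\mu(\rho_\eps(x))^{-1/2}\norm{\sqrt{\mu(\rho)}\,\nabla u}_{2,B}.
\]
Integration in $x$ gives \eqref{F}.

These bounds also show that $b_\eps\to u$ in $L^2_tL^{3/2}_x$, and that $b_\eps$ is bounded in $L^2_tW^{1,p}_x$ for every $p<2$. Interpolation gives convergence in $L^2_tL^q_x$. Finally, $\norm{\rho_\eps-\rho}_1\le C\eps$, while $\rho_\eps^{\pm1}$ and $\rho^{\pm1}$ are bounded in every $L^q$. The remaining claims follow by interpolation, since $\mu'$, $\lambda'$ and $P'$ grow at most polynomially in $s$ and $1/s$.
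\end{proof}

\subsection{The proofs of Theorem \ref{T1}(2) and Theorem \ref{T2}}

\begin{proof}[Proof of Theorem \ref{T1}(2)]
We may assume $\tau\le1$. Fix $t'\in[\tau,T)$ and $t_1$ with $t'<t_1<\min(t'+1,T)$. By \eqref{K} we can choose $t_0\in(t'-\tau,t'-\tau/2)$ with the following properties: \eqref{F} holds at $t_0$, the weakly continuous momentum at $t_0$ equals $\rho(t_0)u(t_0)$, and $\int\mu|\nabla u|^2(t_0)\le4K^2/\tau$. Let $I=[t_0,t_1]$. Constants may now depend on $\tau$, but not on $t'$, $t_1$ or $\eps$.

Let $w_\eps$ solve \eqref{lin} with $(\varrho,b)=(\rho_\eps,b_\eps)$, $\vartheta=1$, $g=0$ and $w_\eps(t_0)=b_\eps(t_0)$. By Lemma \ref{LF} and \eqref{mean}, Proposition \ref{PH} applies with $\Lambda\le C$. A dot on $w_\eps$ or $\phi_\eps$ means $\partial_t+b_\eps\cdot\nabla$.

\emph{Step 1: $w_\eps$ converges weakly to $u$.} Given a smooth field $g$, let $\phi_\eps$ solve the backward problem
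\begin{equation}\label{dual}
-\rho_\eps\dot\phi_\eps=\div\bS_{\rho_\eps}(\phi_\eps)+\rho_\eps g,\qquad \phi_\eps(t_1)=0 .
\end{equation}
After reversing time and the sign of $b_\eps$, this is \eqref{lin} with $\vartheta=0$. Thus \eqref{H1} and \eqref{w1} give
\begin{equation}\label{phib}
\sup_I\big(\norm{\phi_\eps}_6+\norm{\nabla\phi_\eps}_{3/2}\big)+\int_I\big(\|\dot\phi_\eps\|_{3/2}^2+\norm{\nabla\phi_\eps}_6^2\big)dt\le C(g).
\end{equation}
The form $\bS_\varrho(w):\nabla\phi$ is symmetric in $w$ and $\phi$. The equations for $w_\eps$ and $\phi_\eps$ therefore imply
\[
\int_I\!\int\rho_\eps w_\eps\cdot g=\int\big(\eta_\eps*(\rho u)\cdot\phi_\eps\big)(t_0)+\int_I\!\int P(\rho_\eps)\div\phi_\eps .
\]
Next we test the momentum equation of \eqref{NS} with $\phi_\eps$, test \eqref{dual} with $u$, and subtract the last identity. This gives
\begin{align*}
\int_I\!\int\rho_\eps(u-w_\eps)\cdot g
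={}&\int_I\!\int(\rho-\rho_\eps)u\cdot\dot\phi_\eps+\int_I\!\int\rho u\cdot\big((u-b_\eps)\cdot\nabla\phi_\eps\big)\\
&+\int_I\!\int\big(\bS_{\rho_\eps}(\phi_\eps)-\bS_\rho(\phi_\eps)\big):\nabla u+\int_I\!\int\big(P(\rho)-P(\rho_\eps)\big)\div\phi_\eps\\
&+\int\Big(\big(\rho u-\eta_\eps*(\rho u)\big)\cdot\phi_\eps\Big)(t_0).
\end{align*}
By \eqref{K} and \eqref{w1}, we have $\nabla u\in L^2_tL^{3/2}_x$ and $u,\rho u\in L^2_tL^6_x$. In view of \eqref{phib}, the right-hand side is bounded by $C(g)$ times
\[
\norm{(\rho,\mu(\rho),\lambda(\rho),P(\rho))-(\rho_\eps,\mu(\rho_\eps),\lambda(\rho_\eps),P(\rho_\eps))}_{L^\infty_tL^6_x}
+\norm{u-b_\eps}_{L^2_tL^6_x}+\norm{(\rho u-\eta_\eps*(\rho u))(t_0)}_{3/2}.
\]
This tends to zero by Lemma \ref{LF}. Since $w_\eps$ is bounded in $L^\infty(I;L^6)$ and $\rho>0$ a.e., we conclude that $w_\eps\rightharpoonup u$ weakly-$*$ in that space.

\emph{Step 2: passing the estimates to $u$.} By Step 1 and \eqref{H1}, $\int_I\norm{\nabla u}_4^2\le C$. By \eqref{F}, the same bound holds for $b_\eps$. Now \eqref{H2}, \eqref{L1} and \eqref{w1} yield
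\[
\sup_{[t',t_1]}\big(\norm{\sqrt{\rho_\eps}\,\dot w_\eps}_2+\norm{w_\eps}_{W^{1,q}}+\norm{w_\eps}_{W^{2,p}}\big)+\int_{t'}^{t_1}\norm{\dot w_\eps}_{W^{1,p}}^2dt\le C .
\]
Since $b_\eps\to u$ strongly, $\dot w_\eps\to\dot u$ in distributions. By weak lower semicontinuity, $u$ satisfies the same bounds. They control $u_t=\dot u-u\cdot\nabla u$ and $\rho_t=-u\cdot\nabla\rho-\rho\div u$ in $L^\infty_tL^p_x$. As $t'$ and $t_1$ were arbitrary, \eqref{strong} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $h_*=\operatorname{ess\,inf}\rho$, and take the admissible law of Remark \ref{ex} that equals $s^\alpha$ for $s\ge h_*$. The pair $(\rho,u)$ also solves \eqref{NS} for this law. On $[h_*,\infty)$, $\log s$ is a Lipschitz function of $s^{\alpha-1/2}$. Hence \eqref{class} implies \eqref{K}, and Theorem \ref{T1}(2) applies.
\end{proof}

\section{Global existence and large-time behavior}

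\subsection{Construction of the approximate system}

We use the intermediate velocity of Bresch--Desjardins--Zatorska \cite{BDZ} as the Galerkin unknown. For an admissible law no further regularization is needed.

Let $(\rho,u)$ be a regular solution of the continuity equation with $\rho>0$, and put
\[
z=\rho^{-1}\nabla\mu(\rho),\qquad \mathcal R=\rho\dot u+\nabla P-\div\bS_\rho(u).
\]
By \eqref{BD}, $\mu_t+\div(\mu u)+\lambda\div u=0$. The gradient of this equation is
\begin{equation}\label{zeq}
\rho\dot z=-\div\bS_\rho(u)+\div(\mu\bA u).
\end{equation}
We test the definition of $\mathcal R$ with $u$. We also add \eqref{zeq} to it and test the sum with $u+z$. Since $z$ is a gradient, adding the two results gives
\begin{equation}\label{ent}
\begin{split}
&\frac d{dt}\int\Big(\frac\rho2|u|^2+\frac\rho2|u+z|^2+\frac{2\rho^\gamma}{\gamma-1}\Big)\\
&\qquad+\int\Big(\bS_\rho(u):\nabla u+\mu|\bA u|^2+\frac{P'\mu'}\rho|\nabla\rho|^2\Big)=2\int\mathcal R\cdot\Big(u+\frac z2\Big).
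\end{split}
\end{equation}

Suppose that the right-hand side vanishes. Then \eqref{K} holds, with $K$ determined by the mass and the initial entropy. Indeed, $\sqrt\rho\,z=\nabla\Gamma(\rho)$ and $\Gamma'(s)\ge(2Ms)^{-1}$, so $\nabla\log\rho$ is bounded in $L^2$. The inequalities of Jensen and Trudinger give
\[
e^{\overline{\log\rho}}\le\bar\rho\le Ce^{\overline{\log\rho}},
\]
which bounds the mean of $\log\rho$. Lemma \ref{Lk} then bounds $\iint\mu|\nabla u|^2$.

Let $X_N$ be the space of vector-valued trigonometric polynomials of degree at most $N$. We look for $w\in C^1([0,\infty);X_N)$ and $\rho>0$ such that, with $u=w-z/2$,
\begin{equation}\label{gal}
\begin{cases}
\rho_t+\div(\rho w)=\frac12\Delta\mu(\rho),\\[2pt]
\displaystyle\frac d{dt}\int\rho w\cdot\psi=\int\Big(\rho w\otimes u+PI-\tfrac12\bS_\rho(u)-\tfrac12\mu\bA u\Big):\nabla\psi\qquad(\psi\in X_N).
\end{cases}
\end{equation}
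The first equation is $\rho_t+\div(\rho u)=0$. By \eqref{zeq}, the second says that $\mathcal R$ is orthogonal to $X_N$. Since $u+z/2=w\in X_N$, the right-hand side of \eqref{ent} vanishes.

\begin{prop}
For smooth $\rho(0)>0$ and $w(0)\in X_N$, system \eqref{gal} has a global solution, which is smooth in $x$.
\end{prop}

\begin{proof}
For a given $w\in C([0,T];X_N)$, the first equation is a scalar quasilinear parabolic equation. The maximum principle gives
\[
\norm{\log\rho(t)}_\infty\le\norm{\log\rho(0)}_\infty+\int_0^t\norm{\div w}_\infty ds,
\]
so the equation is uniformly parabolic. It has a unique solution on $[0,T]$, which is smooth in $x$ \cite[Chapter V]{LSU}. By energy estimates for differences, the map $w\mapsto\rho$ into $C([0,T];C^2)$ is Lipschitz on bounded sets, with a constant that tends to zero with $T$.

The form $\int\rho\,\psi\cdot\psi'$ is positive definite on $X_N$. Hence the time-integrated second equation defines a contraction for small $T$. On the interval of existence, \eqref{ent} gives \eqref{K} and bounds $\norm{\sqrt\rho\,w}_2$. By \eqref{w1}, $w$ is then bounded in $L^1$, and so in every norm of $X_N$. The solution therefore extends to all times.
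\end{proof}

\subsection{Taking the limit: the proof of Theorem \ref{T1}(1)}

The map $\Gamma:(0,\infty)\to\mathbb R$ is a diffeomorphism, and $\log\Gamma^{-1}$ is Lipschitz. Define $\rho_0^n$ by $\Gamma(\rho_0^n)=\eta_{1/n}*\Gamma(\rho_0)$. Then $\log\rho_0^n$ is bounded in $H^1$, and $\rho_0^n\to\rho_0$ in every $L^q$, $q<\infty$. Choose $N_n\ge n$ and $w_0^n\in X_{N_n}$ with
\[
\norm{\sqrt{\rho_0^n}\,w_0^n-\sqrt{\rho_0}\,u_0-\tfrac12\nabla\Gamma(\rho_0)}_2\le1/n .
\]
The corresponding solutions $(\rho_n,u_n)$ of \eqref{gal} satisfy \eqref{K} on $(0,\infty)$, uniformly in $n$. Moreover $\sqrt{\rho_n}\,u_n(0)\to\sqrt{\rho_0}\,u_0$ in $L^2$.

Fix $T<\infty$. The densities are bounded in $L^\infty_tW^{1,p}_x$ for every $p<2$, and the momenta are bounded in $L^\infty_tL^{3/2}_x$. We apply the Aubin--Lions lemma, using the continuity equation. Along a subsequence, $\rho_n\to\rho$ in $C([0,T];L^q)$ for every $q<\infty$, and $\log\rho\in L^\infty_tH^1_x$. By \eqref{w1}, $\mu(\rho_n)$, $\lambda(\rho_n)$ and $P(\rho_n)$ converge in the same spaces. We may also assume that $u_n\rightharpoonup u$ in $L^2(0,T;W^{1,3/2})$.

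Each fixed trigonometric polynomial $\psi$ is an admissible test function in the momentum equation of \eqref{NS} for $(\rho_n,u_n)$, once $n$ is large. Hence the functions $t\mapsto\int\rho_nu_n\cdot\psi$ are equicontinuous. The embedding of $L^{3/2}$ in the dual of $W^{1,3/2}$ is compact, so
\[
\rho_nu_n\to\rho u\quad\text{in }C\big([0,T];(W^{1,3/2})^*\big).
\]
It follows that $\rho_nu_n\otimes u_n\to\rho u\otimes u$ in distributions. The other terms converge as well, and the initial data are attained. A diagonal argument in $T$ and lower semicontinuity give a weak solution on $(0,\infty)$. It is strong by Theorem \ref{T1}(2). \qed

\subsection{The proof of Theorem \ref{T1}(3)}

Let $t_n\to\infty$. By \eqref{strong} and the Aubin--Lions lemma, a subsequence of $(\rho,u)(t_n+\cdot)$ converges in $C([0,1];L^q\times W^{1,q})$, for every $q<\infty$, to a solution $(\rho_\infty,u_\infty)$ of \eqref{NS}. Since $\int_0^\infty\norm{\nabla u}_{3/2}^2dt<\infty$, we have $\nabla u_\infty=0$. Conservation of mass and momentum gives $u_\infty\equiv\overline{\rho u}/\bar\rho$. The momentum equation then reduces to $\nabla P(\rho_\infty)=0$, so $\rho_\infty\equiv\bar\rho$. The limit does not depend on the sequence, which proves the claim. \qed

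\section{Classical solutions: the proof of Theorem \ref{T3}}

By Remark \ref{ex} it suffices to treat an admissible law. Suppose that $T^*<\infty$. Identity \eqref{ent} holds with $\mathcal R=0$, so $(\rho,u)$ is a weak solution on $(0,T^*)$ and satisfies \eqref{strong}. On $[T^*/2,T^*)$ put
\[
\sigma=\log\rho,\qquad k(t)=\log(e+\norm{\nabla\sigma}_4),\qquad g(t)=1+\norm{\dot u}_8 .
\]
By \eqref{strong}, $u$ is bounded on this interval and $g\in L^2(T^*/2,T^*)$.

\begin{prop}
On $[T^*/2,T^*)$ we have
\begin{gather}
k'\le C\big(\norm{\nabla u}_\infty+g\big),\label{k1}\\
\norm{\nabla u}_\infty\le Ce^{C_2\sup_x\Theta(x,1)}\big(g+\norm{P/\mu}_\infty\sqrt k\big)\le Cg\,e^{C_3\sqrt k},\label{k2}
\end{gather}
where $C_2$ depends only on $\mu$ and $K$.
\end{prop}

\begin{proof}
Let $h(s)=\int_1^sP'(\tau)/\mu(\tau)\,d\tau$ and $E=a\div u-h(\rho)$. By \eqref{hel},
\[
\nabla E+\tfrac12\nabla^\perp\curl u=\rho\dot u/\mu-\mathcal E,
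\qquad\text{so}\qquad \norm{\nabla E}_4\le Cg+C\norm{\nabla u}_\infty\norm{\nabla\sigma}_4 .
\]
The gradient of the equation $\dot\sigma+\div u=0$ can be written as
\[
(\nabla\sigma)^{\cdot}+\frac{\rho h'(\rho)}a\nabla\sigma=-\nabla u^T\nabla\sigma+\frac{\rho a'(\rho)}a(\div u)\nabla\sigma-\frac1a\nabla E .
\]
Since $h'>0$, testing with $|\nabla\sigma|^2\nabla\sigma$ gives \eqref{k1}.

Next we apply Proposition \ref{Ppt} with $r=1$ and $f=(\rho\dot u+\gamma P\nabla\sigma)/\mu$. We have $\norm{\nabla u}_{3/2}\le C$ and
\[
F(x,2^{-j})\le C2^{-j/2}g+C\norm{P/\mu}_\infty\,\beta(x,2^{-j}).
\]
Both inequalities in \eqref{k2} now follow from \eqref{w4}, because $\norm{P/\mu}_\infty\le Ce^{C\norm\sigma_\infty}$.
\end{proof}

If $k$ were bounded, \eqref{k2} would give $\nabla u\in L^2(T^*/2,T^*;L^\infty)$. Lemma \ref{Lc} would then contradict $T^*<\infty$. Hence $k$ is unbounded.

\emph{Proof of part (1).} By \eqref{k1} and \eqref{k2},
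\[
-\frac d{dt}e^{-C_3\sqrt k}\le Cg .
\]
We integrate from $t$ to times $t_n\to T^*$ at which $k(t_n)\to\infty$. This gives $e^{-C_3\sqrt{k(t)}}\le C(T^*-t)^{1/2}$. Therefore $k(t)\ge c\log^2\frac1{T^*-t}$ near $T^*$, which is the first bound in \eqref{rate}. The second follows by integrating \eqref{k1}.

\emph{Proof of part (2).} Under \eqref{mod}, $\sigma$ is uniformly bounded, and $\omega(x,2^{-j})\le2\eps_0/j$ for $j\ge j_1(r_0)$. We use this bound for $j_1\le j\le3k$, the bound $\omega(x,2^{-j})\le C2^{-j/2}e^k$ for $j>3k$, and $\omega\le C$ for $j<j_1$. Thus
\[
\Theta(x,1)\le C(r_0)+2\eps_0\log k .
\]
With $\eps_0=(4C_2)^{-1}$, the first inequality of \eqref{k2} becomes $\norm{\nabla u}_\infty\le Cgk$. By \eqref{k1} and Gronwall's inequality, $k$ is bounded. This contradiction shows that $T^*=\infty$. \qed

\section{Appendix}

\begin{lema}\label{Lc}
Let $(\rho,u)$ be a classical solution on $[t_0,T)$, $T<\infty$, and let $\sigma=\log\rho$. Suppose that $\sigma\in L^\infty(t_0,T;W^{1,4})$, that $u$ is bounded, and that $\nabla u\in L^2(t_0,T;L^\infty)$. Then $(\sigma,u)\in L^\infty(t_0,T;H^3)$.
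\end{lema}

\begin{proof}
Here $\sigma$ is bounded. Put $\nu_1=\mu/(2\rho)\ge c>0$ and $\nu_2=(a-\frac12)\mu/\rho\ge0$. The system takes the form
\begin{gather*}
\sigma_t+u\cdot\nabla\sigma+\div u=0,\\
u_t-\div(\nu_1\nabla u)-\nabla(\nu_2\div u)=-u\cdot\nabla u-\gamma e^{(\gamma-1)\sigma}\nabla\sigma+\mathcal B(\sigma)(\nabla\sigma,\nabla u),
\end{gather*}
where the bilinear form $\mathcal B$ depends smoothly on $\sigma$. Let $\mathcal X=1+\norm\sigma_{H^3}^2+\norm u_{H^3}^2$. For any smooth function $\Psi$ and any $\delta>0$, the Gagliardo--Nirenberg and Moser inequalities give
\begin{align*}
\sum_{i=1}^3\norm{|\nabla^i\Psi(\sigma)|\,|\nabla^{4-i}u|}_2
&\le C\norm{\nabla\sigma}_4\norm{\nabla^3u}_4+C\norm{\nabla u}_\infty\norm\sigma_{H^3}\\
&\le\delta\norm{\nabla^4u}_2+C_\delta\big(1+\norm{\nabla u}_\infty\big)\mathcal X^{1/2}.
\end{align*}
They also give $\norm{u\cdot\nabla u}_{H^2}\le C\norm u_\infty\norm u_{H^3}$.

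We differentiate both equations up to three times and test with the corresponding derivatives of $\sigma$ and $u$. On the right-hand side of the second equation, one derivative is moved onto the test function. The estimate above controls the commutators and the term with $\mathcal B$. For small $\delta$ we obtain
\[
\mathcal X'+c\norm{\nabla^4u}_2^2\le C\big(1+\norm{\nabla u}_\infty^2\big)\mathcal X .
\]
Gronwall's inequality completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BDGP} Balci A Kh, Diening L, Giova R, Passarelli di Napoli A. Elliptic equations with degenerate weights. arXiv:2003.10380 (2020)
\bibitem{BD} Bresch D, Desjardins B. Existence of global weak solutions for a 2D viscous shallow water equations and convergence to the quasi-geostrophic model. Comm. Math. Phys. 238, 211--223 (2003)
\bibitem{BDL} Bresch D, Desjardins B, Lin C K. On some compressible fluid models: Korteweg, lubrication, and shallow water systems. Comm. Partial Differential Equations 28, 843--868 (2003)
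\bibitem{BDZ} Bresch D, Desjardins B, Zatorska E. Two-velocity hydrodynamics in fluid mechanics: Part II. Existence of global $\kappa$-entropy solutions to compressible Navier--Stokes systems with degenerate viscosities. J. Math. Pures Appl. 104, 801--836 (2015)
\bibitem{BVY} Bresch D, Vasseur A F, Yu C. Global existence of entropy-weak solutions to the compressible Navier--Stokes equations with non-linear density dependent viscosities. J. Eur. Math. Soc. 24, 1791--1837 (2022)
\bibitem{CZZ} Chen G-Q G, Zhang J, Zhu S. Global regular solutions of the degenerate compressible Navier--Stokes equations with large initial data of spherical symmetry. arXiv:2512.18545 (2025)
\bibitem{CF} Coifman R R, Fefferman C. Weighted norm inequalities for maximal functions and singular integrals. Studia Math. 51, 241--250 (1974)
\bibitem{Des} Desjardins B. Regularity results for two-dimensional flows of multiphase viscous fluids. Arch. Rational Mech. Anal. 137, 135--158 (1997)
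\bibitem{DK} Dong H, Kim S. On $C^1$, $C^2$, and weak type-$(1,1)$ estimates for linear elliptic operators. Comm. Partial Differential Equations 42, 417--435 (2017)
\bibitem{FHL} Fan J, Huang X, Lei M. Global strong solvability of the two-dimensional compressible Navier--Stokes equations for large initial data. arXiv:2611.29893 (2026)
\bibitem{FJLL} Fan X, Jiang S, Li J, L\"u B. Global strong solutions and large-time behavior for the two-dimensional compressible flow with general bulk viscosity. arXiv:2611.20577 (2026)
\bibitem{FNP} Feireisl E, Novotn\'y A, Petzeltov\'a H. On the existence of globally defined weak solutions to the Navier--Stokes equations. J. Math. Fluid Mech. 3, 358--392 (2001)
\bibitem{GHMZ} Gu Y, Huang X, Meng W, Zhou H. Global-in-time strong solutions for the 2D and 3D generalized compressible Navier--Stokes--Korteweg system with arbitrarily large initial data. arXiv:2603.11762 (2026)
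\bibitem{Hoff} Hoff D. Global solutions of the Navier--Stokes equations for multidimensional compressible flow with discontinuous initial data. J. Differential Equations 120, 215--254 (1995)
\bibitem{HLM} Huang X, Lei M, Meng W. Global existence and large-time behavior of classical axisymmetric solutions to the two-dimensional viscous Saint-Venant equations and related models. arXiv:2611.29974 (2026)
\bibitem{HL} Huang X, Li J. Existence and blowup behavior of global strong solutions to the two-dimensional barotropic compressible Navier--Stokes system with vacuum and large initial data. J. Math. Pures Appl. 106, 123--154 (2016)
\bibitem{HLX} Huang X, Li J, Xin Z. Global well-posedness of classical solutions with large oscillations and vacuum to the three-dimensional isentropic compressible Navier--Stokes equations. Comm. Pure Appl. Math. 65, 549--585 (2012)
\bibitem{HM} Huang X, Meng W. Global classical solutions for arbitrarily large radial data of the compressible Navier--Stokes equations with optimal Bresch--Desjardins viscosities. arXiv:2612.21301 (2026)
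\bibitem{HMZ} Huang X, Meng W, Zhang X. On global classical and weak solutions with arbitrary large initial data to the multi-dimensional viscous Saint-Venant system and compressible Navier--Stokes equations subject to the BD entropy condition under spherical symmetry. arXiv:2512.15029 (2025)
\bibitem{HMZK} Huang X, Meng W, Zhang X. Global regularity of the multi-dimensional compressible Navier--Stokes--Korteweg system with large initial data. arXiv:2602.00455 (2026)
\bibitem{KM} Kuusi T, Mingione G. Universal potential estimates. J. Funct. Anal. 262, 4205--4269 (2012)
\bibitem{LV} Lacroix-Violet I, Vasseur A. Global weak solutions to the compressible quantum Navier--Stokes equation and its semi-classical limit. J. Math. Pures Appl. 114, 191--210 (2018)
\bibitem{Lad} Ladyzhenskaya O A. Solution ``in the large'' of the nonstationary boundary value problem for the Navier--Stokes system with two space variables. Comm. Pure Appl. Math. 12, 427--433 (1959)
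\bibitem{LSU} Ladyzhenskaya O A, Solonnikov V A, Ural'tseva N N. Linear and Quasi-linear Equations of Parabolic Type. Amer. Math. Soc., Providence (1968)
\bibitem{Lan} Lan T. Uniform estimates for elliptic systems with critical Sobolev coefficients. arXiv:2610.22366 (2026)
\bibitem{LX} Li J, Xin Z. Global existence of weak solutions to the barotropic compressible Navier--Stokes flows with degenerate viscosities. arXiv:1504.06826 (2015)
\bibitem{KLi} Li K. Global strong solutions and large-time behavior for radial compressible Navier--Stokes flow with density-dependent viscosities on a disk and in the plane. arXiv:2611.27108 (2026)
\bibitem{LLY} Li Q, Liang Z, Ye Z. Global large-data strong solutions to the 2D barotropic compressible Navier--Stokes equations with linear bulk viscosity. arXiv:2611.29247 (2026)
\bibitem{Lions} Lions P-L. Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models. Clarendon Press, Oxford (1998)
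\bibitem{MN} Matsumura A, Nishida T. The initial value problem for the equations of motion of viscous and heat-conductive gases. J. Math. Kyoto Univ. 20, 67--104 (1980)
\bibitem{MRRS} Merle F, Rapha\"el P, Rodnianski I, Szeftel J. On the implosion of a compressible fluid II: singularity formation. Ann. of Math. 196, 779--889 (2022)
\bibitem{Tru} Trudinger N S. On imbeddings into Orlicz spaces and some applications. J. Math. Mech. 17, 473--483 (1967)
\bibitem{VK} Vaigant V A, Kazhikhov A V. On existence of global solutions to the two-dimensional Navier--Stokes equations for a compressible viscous fluid. Siberian Math. J. 36, 1108--1141 (1995)
\bibitem{VY} Vasseur A F, Yu C. Existence of global weak solutions for 3D degenerate compressible Navier--Stokes equations. Invent. Math. 206, 935--974 (2016)
\bibitem{VH} Vol'pert A I, Hudjaev S I. On the Cauchy problem for composite systems of nonlinear differential equations. Math. USSR-Sb. 16, 517--544 (1972)
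\bibitem{Zhang} Zhang X. Spherically symmetric strong solution of compressible flow with large data and density-dependent viscosities. J. Math. Anal. Appl. 549, 129488 (2025)
\end{thebibliography}

\end{document}
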